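\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Contraction of Random Tensor Networks\\ with Constant Bond Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximate contraction of random tensor networks has been predicted to be easy for projected entangled pair states (PEPS), and for networks whose entries have a small positive mean.
In this paper, both predictions are proved for large constant dimensions on every graph of bounded degree.
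The norm and the local observables of a Gaussian PEPS are approximated to inverse-polynomial error in polynomial time, for all but finitely many pairs of a physical dimension $d\ge2$ and a bond dimension $D$.
A complex Gaussian network on the square lattice is contracted in polynomial time whenever its mean is at least $(1+\delta)/D$ and $D\ge D_0(\delta)$.
The method is an expansion around the averaged network, rearranged into a continued fraction whose error is bounded by fractional moments.
\end{abstract}

\section{Introduction}
\IEEEPARstart{C}{ontracting} a tensor network, that is, evaluating the partition function of a normal factor graph with complex local functions, is a basic task in quantum many-body physics.
It is $\mathsf{\#P}$-hard already for the norm of a PEPS on the square lattice~\cite{swvc}, and exact contraction remains hard on average for Gaussian tensors~\cite{hheg}.
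For approximate contraction of random networks, there are two predictions in the opposite direction.
Gonz\'alez-Garc\'ia et al.\ argued from a replica calculation and from experiments that the norm and the correlation functions of a random PEPS can be estimated efficiently at any fixed bond dimension $D$~\cite{gg}.
Chen et al.\ observed that a random network on the square lattice changes from hard to easy when the mean $\mu$ of its entries reaches about $1/D$~\cite{cjhs}.

To the best of our knowledge, the earlier rigorous results for these models need dimensions that grow with the number $n$ of tensors.
Jiang et al.\ gave a quasi-polynomial algorithm for $\mu\gtrsim1/D$ under the assumption $D\gtrsim n$~\cite{jcsh}.
They use the zero-free interpolation method, whose average-case form goes back to Eldar and Mehraban~\cite{em}; see also~\cite{bhllr}, \cite{kl}.
Lancien and P\'erez-Garc\'ia proved decay of correlations for translation-invariant random PEPS whose dimensions are polynomial in the lattice size~\cite{lp}.
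The case of constant dimension has remained open.

A natural tool for this case is the loop calculus of Chertkov and Chernyak~\cite{cc}, which expands a partition function around a fixed point of belief propagation (BP).
Mori gave its explicit form for non-binary alphabets~\cite{mori}.
On each edge, a holographic transformation makes the BP message the first basis vector, and the other basis vectors can be chosen orthonormal for the Fisher metric.
The same transformation also expands marginals.
Loop series have since been applied to tensor networks~\cite{evenbly}, \cite{sim}.
The associated cluster expansion converges if the loop weights decay uniformly~\cite{mz}, and this has been verified for strongly injective PEPS~\cite{mzmag}.
However, uniform decay fails for Gaussian tensors of fixed dimension.
As $n$ grows, some regions have large weights and some have partition functions close to zero.
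Moreover, a PEPS is not injective when its physical dimension $d$ is small compared with $D$.

This paper expands over vertex subsets around the fixed point of the \emph{averaged} network, in a basis chosen as in~\cite{mori}.
The resulting weights are small in mean square.
Instead of expanding the logarithm of the series, we write ratios of partition functions as a continued fraction, in which every tensor enters a bounded number of times along each branch.
This gives deterministic algorithms with relative error $\varepsilon$ and failure probability $\eta$, running in time $\mathrm{poly}(n,1/\varepsilon,1/\eta)$ for fixed dimensions, in the following cases:
\begin{itemize}
\item complex Gaussian networks whose mean at each vertex $v$ is at least $(1+\delta)D^{-(\deg v)/4}$, for any $\delta>0$ and $D\ge D_0(\delta)$ (Theorem~\ref{thm:bias});
\item Gaussian PEPS with $d\ge2$ and $d^{1/\Delta}D\ge C_0$, where $\Delta$ is the maximum degree and $C_0$ is an absolute constant (Theorems~\ref{thm:norm} and~\ref{thm:obs}).
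\end{itemize}
The first result removes the assumption $D\gtrsim n$ of~\cite{jcsh}, reaches the constant $1$ in the threshold, and holds on all bounded-degree graphs.
The second includes qubits.
On the square lattice it leaves finitely many pairs $(d,D)$ open.
Throughout, the tensors at different vertices are independent.

Several ingredients are known.
The second-moment computation is the usual mapping of a random network to an Ising model~\cite{hayden}, \cite{jcsh}.
Recursions for ratios of polymer partition functions go back to~\cite{gk}, and their truncation for approximate counting follows~\cite{weitz}.
Controlling small denominators by fractional moments is the idea of Aizenman and Molchanov for Anderson localization~\cite{am}.
The new step is the form of the continued fraction, which allows these ideas to be combined.

Section~\ref{sec:pre} defines the models, and Section~\ref{sec:hol} carries out the holographic transformation.
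Section~\ref{sec:cf} introduces the continued fraction and bounds its error, using negative moments that are estimated in Appendix~\ref{apx:neg}.
The algorithms are obtained in Sections~\ref{sec:alg} and~\ref{sec:obs}.
Section~\ref{sec:below} shows that, for large $D$, a mean below the threshold has asymptotically no effect on the value of the network.

\section{Tensor networks and preliminaries}\label{sec:pre}
Let $G=(V,E)$ be a connected simple graph with $n\ge2$ vertices and maximum degree at most $\Delta$.
The set of edges at $v$ is denoted by $\partial v$.
For $S\subseteq V$, let $S^+$ consist of $S$ and its neighbors, and let $b(S)$ be the number of edges with exactly one end in $S$.
Thus $|S^+\setminus S|\le b(S)\le\Delta|S|$.
The components of $S$ are those of the induced subgraph.
A standard complex Gaussian $g$ is circularly symmetric with $\E|g|^2=1$.
Running time is the number of arithmetic operations on complex numbers.

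\begin{definition}[Tensor network]
A tensor network of bond dimension $D$ is a family of functions $A_v\colon\{1,\dots,D\}^{\partial v}\to\mathbb{C}$.
Its value is
\[
\val(A):=\sum_{x\in\{1,\dots,D\}^E}\ \prod_{v\in V}A_v(x_{\partial v}).
\]
\end{definition}

\begin{definition}[Biased Gaussian network]
For given numbers $\mu_v>0$, let $A_v(x)=\mu_v+g_v(x)$, where all $g_v(x)$ are independent standard complex Gaussians.
\end{definition}

\begin{definition}[Gaussian PEPS]
Put the vector $\Phi_e:=D^{-1/2}\sum_{i=1}^D|i\rangle\otimes|i\rangle$ on each edge $e$, with one tensor factor at each end, and let $\Phi:=\bigotimes_e\Phi_e$.
Let $A_v$ be independent $d\times D^{\deg v}$ matrices of independent standard complex Gaussians.
The Gaussian PEPS is $\psi:=(\bigotimes_vA_v)\Phi\in(\mathbb{C}^d)^{\otimes V}$.
A product observable on a non-empty set $X\subseteq V$ is an operator $O=\bigotimes_vO_v$ with non-random factors, where $\|O_v\|\le1$ for $v\in X$ and $O_v=I$ for $v\notin X$.
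Its expectation is $\langle O\rangle:=\langle\psi|O|\psi\rangle/\langle\psi|\psi\rangle$.
\end{definition}

For $X\subseteq U\subseteq V$, let $\cS(X,U)$ be the family of all $S\subseteq U$ such that every component of $S$ meets $X$.
It contains the empty set.
The next lemma bounds sums over this family even when the weight per vertex is close to $1$.

\begin{lemma}\label{lem:count}
Let $0<p<1$, $0<\lambda\le1$ and $0<c\le(1-p)\lambda$. Then
\[
\sum_{S\in\cS(X,U),\,S\ne V}p^{|S|}c^{b(S)}\le(1+\lambda)^{|X|}.
\]
\end{lemma}
\begin{IEEEproof}
Let $\gamma\ne V$ be connected and contain a vertex $x$.
Since $G$ is connected, $b(\gamma)\ge1$, and hence
$p^{|\gamma|}c^{b(\gamma)}\le\lambda\,p^{|\gamma|}(1-p)^{|\gamma^+\setminus\gamma|}$.
The right-hand side is $\lambda$ times the probability that $\gamma$ is the open cluster of $x$ in site percolation with parameter $p$.
The sum over such $\gamma$ is therefore at most $\lambda$.
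The weight of $S$ is the product of the weights of its components.
Assigning each component to its first vertex in $X$ gives the bound.
\end{IEEEproof}

\section{Holographic transformation for random tensors}\label{sec:hol}
\subsection{The gauge of the averaged network}
The value of a network is unchanged if the two ends of every edge are expanded in dual bases~\cite{valiant}, \cite{mori}.
In loop calculus, the basis vector with label $0$ is the BP message.
In both of our models the averaged local functions have rank one, so the averaged network has an obvious fixed point.
Its messages are the constant vector for the biased network and the identity matrix for the PEPS.
Let $\delta_0$ be the tensor that equals $1$ at the all-$0$ assignment and vanishes elsewhere.

\begin{lemma}[Normal form]\label{lem:normal}
In both models, a local change of basis gives independent tensors $T_v=\delta_0+W_v$ on the alphabet $\{0,\dots,q-1\}$ such that
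\begin{equation}\label{eq:cov}
\E W_v(y)=0,\qquad
\E\,W_v(y)\overline{W_v(y')}=\theta_v\,q^{-(\deg v)/2}\,\delta(y,y').
\end{equation}
\begin{enumerate}
\item For the biased network, $q=D$, $\theta_v=\mu_v^{-2}D^{-(\deg v)/2}$ and $\val(A)=\val(T)\,D^{|E|}\prod_v\mu_v$.
\item For the PEPS, $q=D^2$, $\theta_v=1/d$ and $\langle\psi|\psi\rangle=d^n\val(T)$.
\item For a product observable, $\langle\psi|O|\psi\rangle=d^n\val(T^O)$.
Here $T^O_v=\tau_v\delta_0+W^O_v$ is a function of $A_v$, $|\tau_v|\le1$, and $W^O_v$ satisfies~\eqref{eq:cov} with some $\theta_v\le1/d$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
For the biased network, use on every edge a real orthonormal basis whose first vector is $D^{-1/2}(1,\dots,1)$.
Then $A_v$ becomes $\mu_vD^{(\deg v)/2}\delta_0+g_v'$, where $g'_v$ again has independent standard complex Gaussian entries.
Dividing by $\mu_vD^{(\deg v)/2}$ proves 1).

For the PEPS, let $B_0=I/\sqrt D,B_1,\dots,B_{D^2-1}$ be Hermitian $D\times D$ matrices with $\tr(B_iB_j)=\delta(i,j)$.
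Use them at one end of each edge and their transposes at the other end, so that $\langle\Phi_e|B_i\otimes B_j^t|\Phi_e\rangle=\delta(i,j)/D$.
Let $B_{v,y}$ be the corresponding tensor product over $\partial v$, and set
\[
M^O_v:=A_v^*O_vA_v/d,\qquad T^O_v(y):=D^{-(\deg v)/2}\,\tr(B_{v,y}M^O_v).
\]
Expanding every $M_v^O$ in the basis $(B_{v,y})_y$ gives
$d^{-n}\langle\psi|O|\psi\rangle=\langle\Phi|\bigotimes_vM^O_v|\Phi\rangle=\val(T^O)$.
If $a$ is the vector of the entries of $A_v$, then $\tr(B_{v,y}M^O_v)=a^*(O_v\otimes B_{v,y}^t)a/d$.
For a standard complex Gaussian vector, $\E\,a^*Pa=\tr P$, and the covariance of $a^*Pa$ and $a^*P'a$ is $\tr(PP'^*)$.
Hence $\tau_v=\tr(O_v)/d$ and $\theta_v=\tr(O_vO_v^*)/d^2\le1/d$.
This proves 3), and $O=I$ gives 2).
\end{IEEEproof}

In~\cite{mori}, the entries with exactly one non-zero label vanish.
Here they vanish only on average.
In return, the transformation is non-random, and the transformed tensors remain independent.

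\subsection{Weights of the series}
For $U\subseteq V$, let $Z(U)$ be the value of the network with $T_v$ at $v\in U$ and $\delta_0$ elsewhere.
Thus $Z(\varnothing)=1$ and $Z(V)=\val(T)$.
For $S\subseteq V$, define
\[
w(S):=\sum_{y}\prod_{v\in S}W_v(y_{\partial v}),
\]
where $y$ ranges over the assignments that are $0$ on every edge not contained in $S$.
In particular, $w(\varnothing)=1$.

\begin{lemma}\label{lem:series}
We have $Z(U)=\sum_{S\subseteq U}w(S)$, and $w(S\cup S')=w(S)w(S')$ whenever $S^+\cap S'=\varnothing$.
The weights of different sets are orthogonal in $L^2$, and
\begin{equation}\label{eq:var}
\E|w(S)|^2=q^{-b(S)/2}\prod_{v\in S}\theta_v .
\end{equation}
\end{lemma}
\begin{IEEEproof}
Expand the product of the tensors $\delta_0+W_v$.
A factor $\delta_0$ forces all labels at its vertex to be $0$, which gives the first two claims.
Orthogonality holds because the $W_v$ are independent and centered.
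By~\eqref{eq:cov}, different assignments $y$ also contribute orthogonal terms.
If $S$ contains $e$ edges, there are $q^e$ assignments, and $\sum_{v\in S}\deg v=2e+b(S)$.
This gives~\eqref{eq:var}.
\end{IEEEproof}

Thus the weights decay with the volume as soon as $\theta_v<1$, and a large alphabet suppresses the boundary.
For the PEPS, with $M_v:=A_v^*A_v/d$, replacing $T_v$ by $\delta_0$ amounts to replacing $M_v$ by $I$. Hence
\begin{equation}\label{eq:pepsZ}
Z(U)=\|\psi_U\|^2,\qquad \psi_U:=\Bigl(\bigotimes_{v\in U}d^{-1/2}A_v\otimes I\Bigr)\Phi .
\end{equation}

\subsection{Negative moments}
The following bounds take the place of a zero-free region.
They are proved in Appendix~\ref{apx:neg}.

\begin{lemma}\label{lem:neg}
Let $0<t\le1/4$.
\begin{enumerate}
\item There is an absolute constant $K\ge1$ such that, in both models, every complex affine function $f$ satisfies $\E|f(W_v)|^{-t}\le K^t|f(0)|^{-t}$.
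\item For the biased network, $\E|Z(U)|^{-t}\le e^{t^2|U|}$ for all $U$.
\item For the PEPS with $d\ge1$ and $dD\ge2$, $\E\,Z(U)^{-1}\le\bigl(dD/(dD-1)\bigr)^{|U|}$ for all $U\ne V$.
\end{enumerate}
\end{lemma}

Since $Z(U)$ is affine in each $W_v$ and equals $1$ when all of them vanish, 1) shows that $Z(U)\ne0$ almost surely.

\section{A continued fraction for the series}\label{sec:cf}
\subsection{The fraction and its truncation}
For $X\subseteq U\subseteq V$ and $S\in\cS(X,U)$, define
\[
F(X,U):=\frac{Z(U\setminus X)}{Z(U)},\qquad X_S:=(S^+\cap U)\setminus X .
\]

\begin{lemma}\label{lem:cf}
For all $X\subseteq U\subseteq V$,
\begin{equation}\label{eq:cf}
\frac1{F(X,U)}=\sum_{S\in\cS(X,U)}w(S)\,F(X_S,U\setminus X).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Every subset of $U$ splits uniquely into the union $S$ of its components that meet $X$ and a remainder.
The remainder is an arbitrary subset of $U\setminus(X\cup X_S)$.
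By Lemma~\ref{lem:series}, $Z(U)=\sum_Sw(S)Z(U\setminus(X\cup X_S))$.
Divide by $Z(U\setminus X)$.
\end{IEEEproof}

\begin{definition}[Truncated fraction]
For an integer $m\ge0$, let $F_m(\varnothing,U):=1$, and let $F_m(X,U):=0$ if $|X|>m$.
For $1\le|X|\le m$, define
\begin{equation}\label{eq:trunc}
\frac1{F_m(X,U)}:=\sum_{S\in\cS(X,U)}w(S)\,F_{m-|X|}(X_S,U\setminus X).
\end{equation}
\end{definition}

Lemma~\ref{lem:cond} below shows, by induction on $m$, that the right-hand side of~\eqref{eq:trunc} is non-zero almost surely.
Both $F(X,U)$ and $F_m(X,U)$ depend only on the tensors in $U$.

\begin{definition}[Chain]
Let $X_0=X\ne\varnothing$ and $U_0=U$.
A chain of length $k\ge0$ from $(X,U)$ is a sequence $S_0,\dots,S_{k-1}$ such that $S_j\in\cS(X_j,U_j)$, where
\[
X_{j+1}:=(S_j^+\cap U_j)\setminus X_j\ne\varnothing,\qquad U_{j+1}:=U_j\setminus X_j .
\]
\end{definition}

The whole set $X_j$ is removed at step $j$. Therefore
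\begin{equation}\label{eq:disj}
X_0,\dots,X_k\text{ are pairwise disjoint},\qquad S_j\subseteq X_j\cup X_{j+1},\qquad |X_{j+1}|\le|S_j|+b(S_j).
\end{equation}

\begin{lemma}\label{lem:cost}
For $1\le|X|\le m$, the number $F_m(X,U)$ can be computed from the tensors $T_v$ in time $(2q)^{O(\Delta m)}$.
\end{lemma}
\begin{IEEEproof}
A set $S\in\cS(X,U)$ can be generated with a queue that initially contains $X$.
For each vertex of the queue in turn, decide whether it belongs to $S$.
If it does, append its neighbors in $U$ that have not yet been queued.
The vertices ever queued are exactly those of $X\cup X_S$, so $S$ is determined by $|X|+|X_S|$ binary decisions.
Only sets with $|X|+|X_S|\le m$ contribute to~\eqref{eq:trunc}, and they are listed by a binary search tree of depth $m$.
Each of their weights is a sum of at most $q^{\Delta m/2}$ products.

The non-trivial recursive calls correspond to chains with $\sum_{j\le k}|X_j|\le m$.
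There are at most $2^m$ possible sequences of sizes $|X_j|$.
Each belongs to at most $\prod_{j<k}2^{|X_j|+|X_{j+1}|}\le4^m$ chains.
\end{IEEEproof}

\subsection{The truncation error}
Fix $0<t\le1/4$, $\Lambda\ge1$ and $\theta,\kappa>0$.
In this subsection we assume
\begin{align}
\E|w(S)|^2&\le\theta^{|S|}\kappa^{b(S)}&&\text{for all }S\subseteq V,\label{eq:C1}\\
\E|Z(U)|^{-t}&\le\Lambda^{t|U|}&&\text{for all }U\ne V.\label{eq:C2}
\end{align}
The next lemma applies to the truncated fraction as well as to the exact one.
The large constant $K$ is paid only for those vertices of $X$ that lie outside a given interior set $J$.

\begin{lemma}\label{lem:cond}
Let $\varnothing\ne X\subseteq U$, and let $H$ be $F(X,U)$ or $F_m(X,U)$ with $m\ge|X|$.
Let $J\subseteq X$ satisfy $J^+\cap U\subseteq X$ and $J\ne V$.
Then, conditionally on all tensors outside $X$, the expectation of $|H|^t$ is at most $\bigl(K^{|X\setminus J|}\Lambda^{|J|}\bigr)^t$.
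\end{lemma}
\begin{IEEEproof}
By~\eqref{eq:cf} or~\eqref{eq:trunc}, $1/H=\sum_{S\in\cS(X,U)}w(S)c_S$.
The coefficients $c_S$ depend only on the tensors in $U\setminus X$, and $c_S=1$ if $X_S=\varnothing$.
Hence $1/H$ is affine in each $W_x$ with $x\in X$.
Apply Lemma~\ref{lem:neg}.1 successively to the vertices of $X\setminus J$.
At the cost of the factor $K^{t|X\setminus J|}$, this replaces $1/H$ by its value at $W_x=0$, $x\in X\setminus J$.

Only the sets $S$ with $S\cap X\subseteq J$ survive this substitution.
Every component of such a set meets $J$.
It cannot leave $J$, because all neighbors of $J$ in $U$ lie in $X$.
Thus the surviving sets are exactly the subsets of $J$, and each of them has $X_S=\varnothing$.
The remaining sum is $Z(J)$, and~\eqref{eq:C2} completes the proof.
\end{IEEEproof}

To treat observables later, we allow different weights at the top level.
Let $w'(S)$ be a function of the random matrices or tensors at the vertices of $S$, and assume that $w'$ satisfies~\eqref{eq:C1}.
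For $1\le|X|\le m$, define
\[
\cE_m(w';X,U):=\sum_{S\in\cS(X,U)}w'(S)\bigl[F(X_S,U\setminus X)-F_{m-|X|}(X_S,U\setminus X)\bigr].
\]
In particular,
\begin{equation}\label{eq:err}
\cE_m(w;X,U)=\frac1{F(X,U)}-\frac1{F_m(X,U)} .
\end{equation}

\begin{theorem}[Error of the truncated fraction]\label{thm:main}
Assume~\eqref{eq:C1}, \eqref{eq:C2} and $\theta\Lambda^4<1$, and put $s:=t/4$.
There are $z\in(1,2]$ and $\kappa_0>0$, depending only on $t$ and $\theta\Lambda^4$, such that the following holds for $\kappa\le\kappa_0$.
If $X\subseteq U$, $1\le|X|\le m$, and $H$ is $F(X,U)$ or $F_m(X,U)$, then
\[
\E\bigl|H\,\cE_m(w';X,U)\bigr|^s\le2\,(4K)^{|X|}z^{-m}.
\]
\end{theorem}
\begin{IEEEproof}
We expand the error over chains, bound the moment of one term, and sum.

\emph{Expansion.}
Along a chain from $(X,U)$, write
\[
m_j:=m-\sum_{i<j}|X_i|,\qquad F^{(j)}:=F(X_j,U_j),\qquad \hat F^{(j)}:=F_{m_j}(X_j,U_j).
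\]
If $|X_j|>m_j$, then $F^{(j)}-\hat F^{(j)}=F^{(j)}$.
Otherwise, \eqref{eq:err} gives
$F^{(j)}-\hat F^{(j)}=-F^{(j)}\hat F^{(j)}\,\cE_{m_j}(w;X_j,U_j)$.
Terms with $X_S=\varnothing$ do not contribute to $\cE$.
Iterating, we obtain
\begin{equation}\label{eq:chains}
|H\,\cE_m(w';X,U)|\le\sum\ \Bigl|\,w'(S_0)\prod_{j=1}^{k-1}w(S_j)\cdot H\prod_{j=1}^{k}F^{(j)}\cdot\prod_{j=1}^{k-1}\hat F^{(j)}\Bigr| ,
\end{equation}
where the sum is over the chains of length $k\ge1$ with $\sum_{j<k}|X_j|\le m<\sum_{j\le k}|X_j|$.
This set of chains is non-random.

\emph{One term.}
Write a term of~\eqref{eq:chains} as $|P_1P_2P_3P_4|$.
Here $P_1$ and $P_2$ are the products of the weights with even and odd $j$, respectively, $P_3:=H\prod_{j=1}^kF^{(j)}$, and $P_4:=\prod_{j=1}^{k-1}\hat F^{(j)}$.
By~\eqref{eq:disj}, the sets $S_j$ with $j$ of the same parity are disjoint, so their weights are independent.
Since $t\le2$, \eqref{eq:C1} gives
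\[
\E|P_1|^t\;\E|P_2|^t\le\prod_{j<k}\bigl(\theta^{|S_j|}\kappa^{b(S_j)}\bigr)^{t/2}.
\]
For $j\ge1$, apply Lemma~\ref{lem:cond} to $(X_j,U_j)$ with $J:=S_{j-1}\setminus X_{j-1}$.
This is allowed, since $J\subseteq X_j$, $J^+\cap U_j\subseteq X_j$ and $J\ne V$.
Moreover, $X_j\setminus J\subseteq S_{j-1}^+\setminus S_{j-1}$.
Hence, given the tensors outside $X_j$, the $t$-th absolute moments of $F^{(j)}$ and $\hat F^{(j)}$ are at most
$\bigl(\Lambda^{|S_{j-1}|}K^{b(S_{j-1})}\bigr)^t$.
For $H$, take $J=\varnothing$, which gives the bound $K^{t|X|}$.
The factors with index larger than $j$ do not depend on the tensors in $X_j$.
We may therefore integrate out $X_0,X_1,\dots$ in this order, and get
\[
\E|P_3|^t\;\E|P_4|^t\le K^{t|X|}\prod_{j<k}\bigl(\Lambda^{|S_j|}K^{b(S_j)}\bigr)^{2t}.
\]
H\"older's inequality with four factors now gives
\begin{equation}\label{eq:one}
\E|P_1P_2P_3P_4|^s\le K^{s|X|}\prod_{j<k}a^{|S_j|}c^{b(S_j)},
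\qquad a:=(\theta\Lambda^4)^{s/2}<1,\quad c:=(\kappa K^4)^{s/2}.
\end{equation}

\emph{Summation.}
Let $z:=\min\{2,a^{-1/4}\}$ and $p:=az^2<1$.
Choose $\kappa_0$ so that $\kappa\le\kappa_0$ implies $cz^2\le(1-p)(z-1)$.
For $X\ne\varnothing$, define
\[
\Psi(X,U):=\sum\ \prod_{j<k}a^{|S_j|}c^{b(S_j)}z^{|X_{j+1}|},
\]
where the sum is over all chains from $(X,U)$, including the empty chain.
We claim that $\Psi(X,U)\le z^{|X|}$ for $U\ne V$, and that $\Psi(X,V)\le z^{|X|}+1$.
Use induction on $|U|$, and separate the first set of the chain.
The induction hypothesis and~\eqref{eq:disj} give
\[
\Psi(X,U)\le1+\sum_{S\in\cS(X,U),\,X_S\ne\varnothing}a^{|S|}c^{b(S)}z^{2|X_S|}
\le\sum_{S\in\cS(X,U)}p^{|S|}(cz^2)^{b(S)} .
\]
By Lemma~\ref{lem:count} with $\lambda=z-1$, the terms with $S\ne V$ sum to at most $z^{|X|}$.
The term $S=V$ occurs only if $U=V$, and it is at most $1$.
This proves the claim.

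Every chain in~\eqref{eq:chains} has $\sum_{j=1}^k|X_j|>m-|X|$.
Since $x\mapsto x^s$ is subadditive, \eqref{eq:chains} and \eqref{eq:one} yield
\[
\E|H\,\cE_m(w';X,U)|^s\le K^{s|X|}z^{|X|-m}\,\Psi(X,U)\le2\,(4K)^{|X|}z^{-m}.
\]
\end{IEEEproof}

\begin{remark}
The number of factors in H\"older's inequality is four, regardless of the length of the chain.
This is the reason for removing the whole set $X_j$ at each step.
If vertices are removed one at a time, a tensor can reappear at many levels of a branch, and the exponent $s$ would have to decrease with the depth.
\end{remark}

\section{Contraction of random tensor networks}\label{sec:alg}
Enumerate the vertices as $v_1,\dots,v_n$, and let $V_i:=\{v_1,\dots,v_i\}$.
Since $Z(V)=\prod_iF(\{v_i\},V_i)^{-1}$, we use the estimate
\[
\hat Z_m:=\prod_{i=1}^nF_m(\{v_i\},V_i)^{-1}.
\]

\begin{lemma}\label{lem:alg}
Assume the hypotheses of Theorem~\ref{thm:main}, including $\kappa\le\kappa_0$.
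Let $\varepsilon,\eta\in(0,1)$ and $m:=\lceil\log_z(16Kn^2/(\varepsilon\eta))\rceil$.
Then $|\hat Z_m/Z(V)-1|\le\varepsilon$ with probability at least $1-\eta$.
\end{lemma}
\begin{IEEEproof}
By~\eqref{eq:err}, $F/F_m-1=-F\,\cE_m(w;\{v_i\},V_i)$ for the $i$-th factor.
By Theorem~\ref{thm:main} and Markov's inequality, its modulus exceeds $\varepsilon/(2n)$ with probability at most $8Kz^{-m}(2n/\varepsilon)^s\le\eta/n$.
If this happens for no $i$, the relative error is at most $e^{\varepsilon/2}-1\le\varepsilon$.
\end{IEEEproof}

\begin{theorem}[Biased networks]\label{thm:bias}
For every $\delta>0$ there is $D_0$ such that the following holds for all $D\ge D_0$.
Let $A$ be a biased Gaussian network on $G$ with
\[
\mu_v\ge(1+\delta)D^{-(\deg v)/4}\qquad\text{for all }v\in V .
\]
There is a deterministic algorithm that, given $\varepsilon,\eta\in(0,1)$, approximates $\val(A)$ to relative error $\varepsilon$ with probability at least $1-\eta$ over $A$.
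Its running time is $(n/(\varepsilon\eta))^{C\log 2D}$, where $C$ depends only on $\delta$ and $\Delta$.
\end{theorem}
\begin{IEEEproof}
By Lemmas~\ref{lem:normal} and~\ref{lem:series}, \eqref{eq:C1} holds with $\theta=(1+\delta)^{-2}$ and $\kappa=D^{-1/2}$.
Let $t:=\frac14\min\{1,\log(1+\delta)\}$.
By Lemma~\ref{lem:neg}.2, \eqref{eq:C2} holds with $\Lambda=e^t$, and $\theta\Lambda^4\le(1+\delta)^{-1}<1$.
Take $D_0:=\kappa_0^{-2}$.
The theorem follows from Lemmas~\ref{lem:alg} and~\ref{lem:cost}, since $m=O(\log(n/(\varepsilon\eta)))$.
\end{IEEEproof}

On the square lattice with periodic boundary conditions, the assumption reads $\mu\ge(1+\delta)/D$.
The running time is polynomial for constant $D$, and quasi-polynomial for $D=\mathrm{poly}(n)$.

\begin{theorem}[Norm of a PEPS]\label{thm:norm}
There is an absolute constant $C_0$ such that the following holds whenever $d\ge2$ and $d^{1/\Delta}D\ge C_0$.
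There is a deterministic algorithm that, given a Gaussian PEPS on $G$ and $\varepsilon,\eta\in(0,1)$, approximates $\langle\psi|\psi\rangle$ to relative error $\varepsilon$ with probability at least $1-\eta$.
Its running time is $d\,(n/(\varepsilon\eta))^{C\log2D}$, where $C$ depends only on $\Delta$.
\end{theorem}
\begin{IEEEproof}
By~\eqref{eq:var} and $b(S)\le\Delta|S|$,
\[
\E|w(S)|^2=d^{-|S|}D^{-b(S)}\le2^{-|S|}\bigl((2/d)^{1/\Delta}/D\bigr)^{b(S)} .
\]
Hence~\eqref{eq:C1} holds with $\theta=1/2$ and $\kappa=2/C_0$.
Let $t=1/4$.
If $C_0\ge8$, then $dD\ge8$, so Lemma~\ref{lem:neg}.3 and Jensen's inequality give~\eqref{eq:C2} with $\Lambda=8/7$.
Since $\theta\Lambda^4=2048/2401<1$, we may take $C_0:=\max\{8,2/\kappa_0\}$.
Now apply Lemmas~\ref{lem:alg} and~\ref{lem:cost}.
Each $T_v$ is computed from $A_v$ in time $d\,(2D)^{O(\Delta)}$.
\end{IEEEproof}

\section{Local observables and decay of correlations}\label{sec:obs}
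In this section, $d$ and $D$ satisfy the assumptions of Theorem~\ref{thm:norm}, and the absolute constants $s$ and $z$ are those obtained in its proof.
Let $O$ be a product observable on $X$.
For $U\supseteq X$, let $Z^O(U):=\langle\psi_U|O|\psi_U\rangle$ and $\langle O\rangle_U:=Z^O(U)/Z(U)$.
Then $|\langle O\rangle_U|\le1$ and $\langle O\rangle_V=\langle O\rangle$.

Define $w^O(S)$ as $w(S)$ with $W^O_v$ in place of $W_v$, multiplied by $\prod_{x\in X\setminus S}\tau_x$.
By Lemma~\ref{lem:normal}.3 and the computation of~\eqref{eq:var}, $w^O$ satisfies~\eqref{eq:C1}.
Since $T_v^O=T_v$ outside $X$, the proof of Lemma~\ref{lem:cf} gives
\[
\langle O\rangle_U=F(X,U)\sum_{S\in\cS(X,U)}w^O(S)F(X_S,U\setminus X).
\]
For $m\ge|X|$, the corresponding estimate is
\[
\hat O_{m,U}:=F_m(X,U)\sum_{S\in\cS(X,U)}w^O(S)F_{m-|X|}(X_S,U\setminus X).
\]

\begin{theorem}[Local observables]\label{thm:obs}
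For all $U\supseteq X$ and $m\ge|X|$,
\begin{equation}\label{eq:obs}
\E\bigl|\hat O_{m,U}-\langle O\rangle_U\bigr|^s\le4\,(4K)^{|X|}z^{-m}.
\end{equation}
Consequently, $\langle O\rangle$ can be approximated to additive error $\varepsilon$, with probability at least $1-\eta$, in time $d^2\bigl(2^{|X|}/(\varepsilon\eta)\bigr)^{C\log2D}$, where $C$ depends only on $\Delta$.
\end{theorem}
\begin{IEEEproof}
Using~\eqref{eq:err}, one obtains
\[
\hat O_{m,U}-\langle O\rangle_U=F_m(X,U)\bigl[\langle O\rangle_U\,\cE_m(w;X,U)-\cE_m(w^O;X,U)\bigr].
\]
Since $|\langle O\rangle_U|\le1$, two applications of Theorem~\ref{thm:main} give~\eqref{eq:obs}.
For the algorithm, take $U=V$ and $m=O(|X|+\log(1/(\varepsilon\eta)))$, and use Markov's inequality and Lemma~\ref{lem:cost}.
Only the tensors visited by the recursion have to be transformed.
\end{IEEEproof}

\begin{corollary}[Exponential decay of correlations]
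There are absolute constants $C_1,\gamma>0$ such that, for observables $O_x,O_y$ of norm at most $1$ at vertices $x,y$ at distance $\ell\ge1$,
\[
\E\bigl|\langle O_xO_y\rangle-\langle O_x\rangle\langle O_y\rangle\bigr|\le C_1e^{-\gamma\ell}.
\]
\end{corollary}
\begin{IEEEproof}
Let $B$ be the set of vertices within distance $m$ of $X$.
A set $S_j$ that contributes to $\hat O_{m,U}$ lies in $X_0\cup\dots\cup X_{j+1}$.
This union has at most $m$ vertices, and each of its components meets $X$.
Thus $S_j$ lies within distance $m-1$ of $X$, and $S_j^+\subseteq B$.
The same sets, with the same $X_j$, therefore contribute for $U=V$ and for $U=B$, so that $\hat O_{m,V}=\hat O_{m,B}$.
By~\eqref{eq:obs},
\begin{equation}\label{eq:local}
\E|\langle O\rangle-\langle O\rangle_B|^s\le8\,(4K)^{|X|}z^{-m}.
\end{equation}
We may assume $\ell\ge6$. Let $m:=\lfloor\ell/2\rfloor-1$.
The balls $B_x$ and $B_y$ of radius $m$ are disjoint and non-adjacent, and hence
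$\langle O_xO_y\rangle_{B_x\cup B_y}=\langle O_x\rangle_{B_x}\langle O_y\rangle_{B_y}$.
Apply~\eqref{eq:local} to $O_x$, $O_y$ and $O_xO_y$.
This bounds the $s$-th absolute moment of the correlation by $O(z^{-m})$.
Since the correlation has modulus at most $2$, its first absolute moment is also $O(z^{-m})$.
\end{IEEEproof}

\section{Bias below the threshold}\label{sec:below}
The condition $\theta_v<1$ in Theorem~\ref{thm:bias} marks a change in the series itself.
When $\theta_v>1$ and $D$ is large, the series is dominated by the term $w(V)$, which does not see the bias.

\begin{theorem}\label{thm:below}
Fix $0<\rho<1$, and let $\mu_v=\rho D^{-(\deg v)/4}$.
Let $g$ be the network obtained from the biased network $A$ by subtracting the means.
If $n\to\infty$ and $D/n^2\to\infty$, then $\val(A)/\val(g)\to1$ in probability.
\end{theorem}
\begin{IEEEproof}
Here $\theta_v=\rho^{-2}$ and $\val(A)/\val(g)=Z(V)/w(V)$.
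Use orthogonality and~\eqref{eq:var}, and pass to complements.
Lemma~\ref{lem:count} with $X=U=V$, $p=\rho^2$ and $\lambda=D^{-1/2}/(1-\rho^2)$ gives
\[
\rho^{2n}\,\E|Z(V)-w(V)|^2=\sum_{S\ne\varnothing}\rho^{2|S|}D^{-b(S)/2}\le(1+\lambda)^n-1+\rho^{2n}=o(1).
\]
Regarding each $g_v$ as a matrix with one row, we have $\rho^nw(V)=(\bigotimes_vg_v)\Phi$.
Fix a vertex $u$ and condition on all other tensors.
Then $\rho^nw(V)$ is a circularly symmetric Gaussian.
Its variance is the quantity $Z(V\setminus\{u\})$ of~\eqref{eq:pepsZ} for a PEPS with $d=1$.
By Lemma~\ref{lem:neg}.3, for every $r>0$,
\[
\Pr\bigl(\rho^{2n}|w(V)|^2\le r\bigr)\le r\,\bigl(D/(D-1)\bigr)^{n-1}=(1+o(1))\,r .
\]
The two estimates imply the theorem.
\end{IEEEproof}

Thus, if $1+\delta$ in Theorem~\ref{thm:bias} could be replaced by some $\rho<1$, then Gaussian networks of mean zero with $D=n^3$ could be contracted to relative error $o(1)$ in quasi-polynomial time.
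We do not prove that this last problem is hard.

\appendices
\section{Proof of Lemma~\ref{lem:neg}}\label{apx:neg}
\begin{IEEEproof}[Proof of 1)]
We use the inequality of Carbery and Wright~\cite{cw} in the following form.
There is an absolute constant $C_2$ such that every non-zero real polynomial $h$ of degree at most $2$ in independent real Gaussians satisfies
\[
\Pr\bigl(|h|\le r\,(\E h^2)^{1/2}\bigr)\le C_2\,r^{1/2}\qquad\text{for all }r>0 .
\]
Assume $f(0)\ne0$, and let $h:=\mathrm{Re}\,\bigl(f(W_v)/f(0)\bigr)$.
In both models, $h$ is such a polynomial.
It has mean $1$, so $\E h^2\ge1$.
Therefore $\E|h|^{-1/4}\le1+C_2\int_1^\infty u^{-2}\,\mathrm{d}u=1+C_2$.
Since $|f(W_v)|\ge|f(0)|\,|h|$, Jensen's inequality gives the claim with $K=(1+C_2)^4$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of 2)]
Let $v\in U$.
Given the other tensors, $Z(U)/Z(U\setminus\{v\})=1+\xi$ with a circularly symmetric Gaussian $\xi$.
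For $0\le r<1$, Parseval's identity applied to $(1+re^{i\phi})^{-t/2}$ gives
\[
\frac1{2\pi}\int_0^{2\pi}|1+re^{i\phi}|^{-t}\,\mathrm{d}\phi\le1+\sum_{k\ge1}\binom{-t/2}{k}^2 .
\]
The same bound holds for $r>1$, since then $|1+re^{i\phi}|\ge|1+r^{-1}e^{-i\phi}|$.
Moreover,
\[
\Bigl|\binom{-t/2}{k}\Bigr|=\frac t{2k}\prod_{j=1}^{k-1}\Bigl(1+\frac t{2j}\Bigr)\le\frac t{2k}(ek)^{t/2}.
\]
For $t\le1/4$, the sum of the squares is at most $\frac14t^2e^{1/4}\sum_{k\ge1}k^{-7/4}\le t^2$.
Hence $\E|1+\xi|^{-t}\le e^{t^2}$, and induction on $|U|$ proves the claim.
\end{IEEEproof}

\begin{IEEEproof}[Proof of 3)]
Let $\varnothing\ne U\ne V$.
Since $G$ is connected, some edge $e$ joins a vertex $v\in U$ to a vertex outside $U$.
By~\eqref{eq:pepsZ}, $Z(U)=\tr(\Omega M_v)$, where $\Omega$ is the partial trace of $|\psi_{U\setminus\{v\}}\rangle\langle\psi_{U\setminus\{v\}}|$ onto the bond spaces at $v$.
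The matrix $\Omega$ is positive semidefinite, is independent of $A_v$, and has trace $Z(U\setminus\{v\})$.
No matrix $A_u$ with $u\in U\setminus\{v\}$ acts on $\Phi_e$.
Hence $\Omega=\Omega'\otimes I/D$, where the second factor belongs to $e$.

Diagonalize $\Omega'$ and use the unitary invariance of $A_v$.
Given the other tensors, this yields
\[
\frac{Z(U)}{Z(U\setminus\{v\})}=\sum_i\lambda_iY_i,\qquad\lambda_i\ge0,\quad\sum_i\lambda_i=1,
\]
where each $Y_i$ is the average of $dD$ independent exponential variables of mean $1$.
By convexity, the conditional expectation of the reciprocal is at most $\E Y_1^{-1}=dD/(dD-1)$.
Induction on $|U|$ completes the proof.
\end{IEEEproof}

\end{document}
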